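\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\pr}[1]{\langle #1\rangle}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
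\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\title{A uniform point count for generalized affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a split reductive group with simply connected derived group, over a local field with residue field $\mathbb F_q$. We prove that the number of points of a generalized affine Springer fiber $X_\ga^\la$, counted modulo the centralizer of $\ga$, is $m_{\la\mu}\,q^{\pr{\rho,\la}+(d(\ga)-c(\ga))/2}$ up to a factor between $e^{-C/q}$ and $e^{C/q}$. Here $m_{\la\mu}$ is the weight multiplicity in Chi's conjecture on irreducible components. The constant $C$ is independent of $\ga$, of $\la$ and of the field. There is no restriction on $q$ or on the characteristic, and the order $1/q$ of the error is optimal.
\end{abstract}
\maketitle

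\section*{Introduction}
\subsection{Background and motivation}
Let $F$ be a non-archimedean local field with integers $\cO$, uniformizer $\varpi$ and residue field $k=\mathbb F_q$. Let $G$ be a split connected reductive group whose derived group is simply connected, and put $K=G(\cO)$. For $\ga\in G(F)$ regular semisimple and $\la$ a dominant coweight, Kottwitz and Viehmann \cite{KV} introduced a variety $X_\ga^\la$ with
\[X_\ga^\la(k)=\{g\in G(F)/K\mid g^{-1}\ga g\in K\varpi^\la K\}.\]
It is nonempty over $\bar k$ exactly when the Newton point $\nu_\ga$ satisfies $\nu_\ga\le\la$. Chi \cite{Chi17} studied the following two statements about it over $\bar k$.
\begin{itemize}
\item Its dimension is $\pr{\rho,\la}+\frac12(d(\ga)-c(\ga))$, with $d(\ga)$ and $c(\ga)$ as in the theorem below.
\item The centralizer of $\ga$ has $m_{\la\mu}$ orbits on its top-dimensional components. Here $\mu$ is the smallest dominant coweight with $\nu_\ga\le\mu$, and $m_{\la\mu}$ is the multiplicity of the weight $\mu$ in the irreducible representation $V_\la$ of the dual group.
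\end{itemize}
He proved both for split $\ga$ and conjectured the second in general. When the residue characteristic does not divide the order of the Weyl group, both are now known. The first is due to Bouthier and Chi \cite{BC,Chi22} in equal characteristic, and to He and Chi \cite{He23,Chi24} in mixed characteristic. The second was proved by He \cite{He25} for integral $\nu_\ga$ and by Shimada \cite{Sh} in general.

The arithmetic invariant of $X_\ga^\la$ is its number of points modulo the centralizer:
\[|X_\ga^\la|:=\sum_{\ga'}\ \sum_{x\in G_{\ga'}(F)\backslash X^\la_{\ga'}(k)}\vol(\mathrm{Stab}(x))^{-1}.\]
Here $\ga'$ runs over the $G(F)$-classes in the stable class of $\ga$, and the parahoric subgroup of the torus $G_{\ga'}(F)$ has volume $1$. This number is the stable orbital integral $\mathrm{SO}_\ga(\one_{K\varpi^\la K})$.

By the Lang--Weil estimate, the two statements above describe $|X_\ga^\la|$ in one limit: $\ga$ and $\la$ are fixed, and $F$ is replaced by large unramified extensions. They give no information over a given field. The dimension of $X_\ga^\la$ is unbounded as $\ga$ and $\la$ vary, so the Lang--Weil error is not under control.

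The published uniform results are of two kinds. Shin and Templier, with appendices by Kottwitz and by Cluckers, Gordon and Halupczok \cite{ST}, bound normalized orbital integrals from above by $q^{a+b\|\la\|}$ in large residue characteristic. For $\la=0$ and large residue characteristic, the work of Aizenbud--Avni \cite{AA} and Cluckers--Glazer--Hendel \cite{CGH} on maps with rational singularities applies to the Steinberg map and gives a main term.

\subsection{Main results}
We show that the dimension formula and the component count determine the size of $|X_\ga^\la|$ over every local field, uniformly in all the data.

\begin{thm*}
There is a constant $C$, depending only on the root datum of $G$, with the following property. For every non-archimedean local field $F$, every regular semisimple $\ga\in G(F)$ and every dominant coweight $\la\ge\nu_\ga$,
\[e^{-C/q}\ \le\ \frac{|X_\ga^\la|}{m_{\la\mu}\;q^{\pr{\rho,\la}+\frac12(d(\ga)-c(\ga))}}\ \le\ e^{C/q},\]
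where
\begin{itemize}
\item $d(\ga)$ is the valuation of $D(\ga)=\det(1-\mathrm{Ad}\,\ga\mid\mathfrak g/\mathfrak g_\ga)$;
\item $c(\ga)$ is the Artin conductor of the Galois module $X_*(G_\ga)_\bQ$.
\end{itemize}
\end{thm*}

If $G_\ga$ is tamely ramified, $c(\ga)$ is the rank of $G$ minus the split rank of $G_\ga$ over the maximal unramified extension, as in \cite{Chi17}. The theorem is proved in \S\ref{general}. Through the Lang--Weil estimate it contains the two statements above for $\ga$ defined over a local field. It also compares every stable orbital integral with the Satake transform $\hat f$.

\begin{cor*}
There is a constant $C'$, depending only on the root datum, such that for all $F$ and $\ga$ as above and all $f\ge0$ in the spherical Hecke algebra,
\[e^{-C'/q}\hat f(\mu)\ \le\ q^{-\frac12(d(\ga)-c(\ga))}\,\mathrm{SO}_\ga(f)\ \le\ e^{C'/q}\hat f(\mu).\]
\end{cor*}

\begin{rem}
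The order $1/q$ cannot be improved. Take $G=\mathrm{GL}_2$, $\la=(1,-1)$, and $\ga\in K$ with regular semisimple reduction. The main term is $q$. Counting the vertices of the tree at distance one from the fixed set of $\ga$ gives $|X_\ga^\la|=q-1$ if $\ga$ is split and $q+1$ otherwise. We do not compute $C$, and we treat neither non-split groups nor equidimensionality.
\end{rem}

Like \cite{He25,Sh}, we start from Deligne--Lusztig reduction and the known results on components of affine Deligne--Lusztig varieties. Three further steps give uniformity. A formula for volumes of Newton strata controls all lower order terms at once, for all $\la$. A degree argument turns dimension bounds into bounds uniform in $\ga$ and $F$. Finally, for small $q$ we show that almost all top-dimensional components come from Coxeter elements when $\la$ is large.

\subsection{Organization of the article}
In \S\ref{recollection} we express orbital integrals through reduction paths and estimate the weights of the paths. In \S\ref{residue} we study the varieties over $k$ attached to the ends of the paths. The uniformity principle is proved in \S\ref{uniform}. We treat central Newton points in \S\ref{basic} and deduce the general case in \S\ref{general}.

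\subsection{Notations and conventions}
\subsubsection{Group theoretic notations}
We take $G$ and a Borel pair $T\subset B=TU$ over $\bZ$. Let $G_0$ be the derived group, $T_0=T\cap G_0$, and $\det:G\to G/G_0$ the quotient map. Let $\La=X_*(T)$, let $\alpha_1,\dots,\alpha_r$ be the simple roots, and let $N$ be the number of positive roots, whose half sum is $\rho$. Fix characters $\omega_i$ of $T$ extending the fundamental weights. We write $\nu\le\nu'$ if $\nu'-\nu$ is a nonnegative rational combination of simple coroots.

Let $W(q)$ be the Poincar\'e polynomial of the Weyl group $W$, let $\tilde W=\La\rtimes W$, and let $I\subset K$ be a standard Iwahori subgroup. We write $\one_\la$ and $\one_w$ for the characteristic functions of $K\varpi^\la K$ and $IwI$. The unramified extension of $F$ of degree $m$ is $F_m$, with integers $\cO_m$ and residue field $k_m$. The completion of their union is $\breve F$. We extend $\val$ and $|\cdot|=q^{-\val}$ to $\bar F$.

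\subsubsection{Conventions on estimates}
Unless stated otherwise, ``bounded'' and $O(\cdot)$ refer to bounds depending only on the root datum. We write $a\approx b$ if $a=b\,e^{O(1/q)}$. For positive numbers this means that $a=b(1+O(1/q))$ and $b=O(a)$.

A scheme, morphism or constructible set has \emph{bounded complexity} if it is described by boundedly many polynomials of bounded degree in boundedly many variables, with arbitrary coefficients. Over a field, the usual operations (images, radicals, singular loci, ideal membership) preserve bounded complexity \cite{vdDS}. A $k$-variety of bounded complexity and dimension $n$ has $O(q^n)$ points and bounded Betti numbers \cite{Katz}.

\section{Recollection on orbital integrals and reduction paths}\label{recollection}
\subsection{Normalized orbital integrals}
Let $\omega_G$, $\omega_{G_0}$, $\omega_T$ be invariant top forms that are generators over $\bZ$. Conjugating $T$ to $G_\ga$ over $\bar F$ turns $\omega_G/\omega_T$ into a form $\omega$ on $G/G_\ga$, well defined up to sign. The stable class of $\ga$ is $(G/G_\ga)(F)$. Put
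\[S(\ga,f)=|D(\ga)|^{1/2}\int_{(G/G_\ga)(F)}f\,|\omega|.\]
The $|\omega_G|$-volume of $K$ is $\approx1$. By the theorem of Chai, Yu and de Shalit \cite{CY}, $|\omega_T|$ is $q^{-c(\ga)/2}$ times the measure given by the N\'eron model of $G_\ga$. Hence
\begin{equation}\label{count-S}
\mathrm{SO}_\ga(f)\approx q^{\frac12(d(\ga)-c(\ga))}S(\ga,f)\qquad(f\ge0).
\end{equation}

Let $M$ be a Levi subgroup with $\ga\in M(F)$, and let $f^M$ be the normalized constant term of a spherical function $f$. The rational classes in the stable class of $\ga$ are indexed by $H^1(F,G_\ga)$, both in $G$ and in $M$. So parabolic descent reads
\begin{equation}\label{descent}
S(\ga,f)=\frac{W(q^{-1})}{W_M(q^{-1})}\,S^M(\ga,f^M).
\end{equation}
The Satake transform is $\hat f(\xi)=f^T(\varpi^\xi)$. By \cite{Kato,Lu83}, the function with transform $\xi\mapsto q^{\pr{\rho,\la}}m_{\la\xi}$ is $\one_\la$ plus a nonnegative function. Therefore
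\begin{equation}\label{LK}
0\le\hat\one_\la(\xi)\le q^{\pr{\rho,\la}}m_{\la\xi}.
\end{equation}
Moreover $q^{-\pr{\rho,\la}}\hat\one_\la(\xi)$ is a polynomial in $q^{-1}$ with constant term $m_{\la\xi}$.

\subsection{Volumes of Newton strata}
If the semisimple part of $g\in G(F)$ is conjugate to $t\in T(\bar F)$, its Newton point is the dominant conjugate of $\val(t)\in\La_\bQ$. Let $G_\nu$ be the set of elements with Newton point $\nu$. Let $M$ be the standard Levi subgroup centralizing $\nu$, and $Q_M^+$ the monoid generated by its simple coroots. By \cite{KV}, conjugation gives a bijection $G(F)\times^{M(F)}M_\nu\to G_\nu$ on regular semisimple elements.

Suppose $G_\nu\neq\emptyset$. Then $\nu$ pairs integrally with the characters of $M$. Writing $\{\cdot\}$ for the fractional part, we get an integral coweight
\[\eta=\nu-\sum_i\{\pr{\omega_i,\nu}\}\,\alpha_i^\vee,\]
and only coroots of $M$ occur in the sum. It is the unique point of $\La$ in $\nu-\sum_i[0,1)\alpha_i^\vee$. With the Haar measure for which $K$ has volume $1$, put
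\[\Av_\nu(f)=q^{-\pr{\rho,\eta}}\int_{G_\nu}f .\]
The next lemma is a form of Clozel's formula for compact traces \cite{Clo}, for the trivial representation.

\begin{lem}\label{volume}
For spherical $f$,
\[\Av_\nu(f)=\Av^M_\nu(f^M)=\sum_{\beta\in Q_M^+}\hat f(\eta-\beta)\,q^{-\pr{\rho,\beta}}.\]
\end{lem}
\begin{proof}
On $M_\nu$ we have $|\det(1-\mathrm{Ad}\mid\mathfrak g/\mathfrak m)|=q^{\pr{2\rho,\nu}}$. Weyl integration and parabolic descent give $\int_{G_\nu}f=q^{\pr{\rho,\nu}}\int_{M_\nu}f^M$. Since $\pr{\rho,\eta}=\pr{\rho,\nu}+\pr{\rho_M,\eta}$, this is the first equality.

For any dominant $\nu\in\La_\bQ$, let $\La_\nu$ be the set of $\xi\in\La$ such that $\nu-\xi$ is a nonnegative combination of the simple coroots of the centralizer of $\nu$. By Langlands' lemma these sets partition $\La$. We claim that
\[\int_{G_\nu}f=\sum_{\xi\in\La_\nu}\hat f(\xi)q^{\pr{\rho,\xi}}.\]
For noncentral $\nu$ this follows from the first paragraph, by induction on the semisimple rank. For central $\nu$ we may assume that $f$ is supported where $\val\det$ equals the image of $\nu$. The claim then follows by subtracting the noncentral cases from the identity $\int f=\sum_\xi\hat f(\xi)q^{\pr{\rho,\xi}}$. Finally, $\La_\nu=\eta-Q_M^+$ when $G_\nu\ne\emptyset$.
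\end{proof}

\subsection{Reduction paths}
Suppose $w\in\tilde W$ is not of minimal length in its conjugacy class. By \cite{HN14}, length-preserving conjugations by simple reflections lead from $w$ to an element $w'$ with $\ell(sw's)=\ell(w')-2$ for some simple $s$. Modulo commutators in the Iwahori--Hecke algebra,
\[\one_w\equiv(q-1)\one_{sw'}+q\one_{sw's}.\]
We iterate this for every $w\in W\varpi^\la W$, with choices independent of $F$, and obtain
\begin{equation}\label{paths}
\one_\la\equiv\sum_p(q-1)^{a_p}q^{b_p}\one_{w_p}.
\end{equation}
The sum is over \emph{paths} $p$. A path leads from some $w\in W\varpi^\la W$ to an element $w_p$ of minimal length, with $\ell(w)=\ell(w_p)+a_p+2b_p$. Put $n_p=a_p+b_p+\ell(w_p)$. All elements of $Iw_pI$ have the same Newton point $\nu$, and $\ell(w_p)\ge\pr{2\rho,\nu}$; see \cite{HN14,He23}. Let $\mathcal P(\la,\nu)$ be the set of paths with a given Newton point $\nu$.

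For central $\nu$, let $\tau\in\tilde W$ be the element of length zero with Newton point $\nu$. A set $J$ of affine simple reflections is \emph{spherical} if $W_J$ is finite, and then $N_J$ denotes the length of the longest element $w_J$. A $\tau$-stable spherical set is \emph{very special} if $N_J$ is maximal among such sets. The \emph{support} of $v\tau$ is the smallest $\tau$-stable $J$ with $v\in W_J$.

\begin{thm}\label{known}
Suppose $G_\nu\ne\emptyset$.
\begin{enumerate}
\item The conditions $\mathcal P(\la,\nu)\ne\emptyset$, $\nu\le\la$ and $m_{\la\eta}\ne0$ are equivalent.
\item Every $p\in\mathcal P(\la,\nu)$ has $n_p\le N+\pr{\rho,\la+\eta}$. Equality holds for exactly $m_{\la\eta}$ paths, which we call top paths.
\item Let $\nu$ be central. Then $w_p=v_p\tau$ has spherical support, and the support is very special if $p$ is a top path.
\end{enumerate}
\end{thm}

This restates known theorems on the affine Deligne--Lusztig variety $X_\la(b)$, for $b$ with Newton point $\nu$. The preimage of $X_\la(b)$ in the affine flag variety is a disjoint union of pieces indexed by $\mathcal P(\la,\nu)$. The piece of $p$ has pure dimension $n_p-\pr{2\rho,\nu}$, and the $\sigma$-centralizer of $b$ is transitive on its components. For central $\nu$ the stabilizers are parahoric subgroups whose type is the support of $w_p$. See \cite[Theorem 4.8]{He14} and \cite[\S\S2--3]{HNY}. The theorem then combines four results:
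\begin{itemize}
\item the nonemptiness criterion \cite{Ga};
\item the formula $\dim X_\la(b)=\pr{\rho,\la+\eta-2\nu}$ \cite{GHKR,Vi,Ko};
\item the Chen--Zhu conjecture, that there are $m_{\la\eta}$ orbits of top-dimensional components \cite{Nie22,ZZ};
\item the theorem that their stabilizers are very special \cite[Theorem A, Proposition 2.2.5]{HZZ}.
\end{itemize}

\begin{cor}\label{minuscule}
We have $\eta\in W\mu$. Moreover $m_{\la,\eta-\beta}\le m_{\la\mu}$ for all $\beta$ in the coroot lattice of $M$.
\end{cor}
\begin{proof}
By (1), $\eta$ is a weight of $V_\la$ exactly when $\mu\le\la$. This gives the first claim, as observed in \cite{Sh}. Applied to $M$, it shows that $\eta$ is $W_M$-conjugate to the smallest $M$-dominant coweight in its class modulo the coroot lattice of $M$. Weight multiplicities decrease along the dominance order, which gives the second claim.
\end{proof}

Define the \emph{weight} of $p\in\mathcal P(\la,\nu)$ by $\pi_p=(1-q^{-1})^{a_p}q^{n_p-N-\pr{\rho,\la+\eta}}$. Integrating \eqref{paths} over $G_\nu$ gives
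\begin{equation}\label{total}
W(q^{-1})\Av_\nu(\one_\la)=q^{\pr{\rho,\la}}\sum_{p\in\mathcal P(\la,\nu)}\pi_p .
\end{equation}

\begin{prop}\label{weights}
Each top path has weight $\approx1$. The other paths have total weight $O(m_{\la\mu}/q)$. In particular $\Av_\nu(\one_\la)\approx m_{\la\mu}q^{\pr{\rho,\la}}$.
\end{prop}
\begin{proof}
For a top path starting at $w$ we have $a_p=2n_p-\ell(w)-\ell(w_p)$. Since $\ell(w)\ge\pr{2\rho,\la}-N$ and $\ell(w_p)\ge\pr{2\rho,\eta}$, this gives $a_p\le3N$. So $(1-q^{-1})^{3N}\le\pi_p\le1$.

By Lemma~\ref{volume}, \eqref{LK} and Corollary~\ref{minuscule}, we have $\Av_\nu(\one_\la)\le(1-q^{-1})^{-r}m_{\la\mu}q^{\pr{\rho,\la}}$. By \eqref{total}, the total weight is at most $m_{\la\mu}(1+O(1/q))$. Subtracting the top paths gives the result.
\end{proof}

\section{Geometry over the residue field}\label{residue}
In \S\S\ref{residue}--\ref{basic} the Newton point $\nu=\nu_\ga$ is central. After multiplying $\ga$ by a central element, we may assume that $\nu$ lies in a fixed finite set. Let $r_\nu$ be the number of $i$ with $\pr{\omega_i,\nu}\in\bZ$. By \cite{Ko}, the fixed space of $\tau$ in the reduced apartment has dimension $r_\nu$, and $r-r_\nu=-2\pr{\rho,\eta}$. In particular a very special set consists of $r_\nu$ orbits of $\tau$.

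Put $\delta=\det\ga$. Let $\chi_i$ be the irreducible character of highest weight $\omega_i$, and $\chi=(\chi_1,\dots,\chi_r)$. The geometric class of $\ga$ is the fiber of $\chi:\det^{-1}(\delta)\to\bA^r$ through $\ga$. By Weyl's Jacobian formula and \cite[8.2]{St65}, $S(\ga,f)$ is the density at $\chi(\ga)$ of $\chi_*(f|\omega_{G_0}|)$, with respect to the measure $q^{\sum_i\pr{\omega_i,\nu}}da$ on $F^r$. Volumes in $G_0(F)$ and $F^r$ will refer to these two measures.

An element of $G(\bar k)$ is regular if and only if $d\chi$ is surjective on the tangent space of its $G_0$-coset \cite[8.1]{St65}.

\subsection{Reduction of parahoric cosets}
Let $n\in N_G(T)(F)$ have determinant $\delta$ and fix a point $x\in X_*(T_0)_\bQ$ of the reduced apartment. Here $t\in T(F)$ acts by translation by $-\val(t)$. Let $P\subset G_0(F)$ be the parahoric subgroup generated by $T_0(\cO)$ and the root elements $u_\alpha(b)$ with $\val b+\pr{\alpha,x}\ge0$. Let $P_j$, $j>0$, be its Moy--Prasad subgroups, and $P^+$ their union.

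Fix compatible roots of $\varpi$. For $g\in Pn$ the element $\tilde g=\varpi^{x-\nu}g\varpi^{-x}$ is integral, and we denote its reduction by $\bar g$. This identifies $Pn/P^+$ with the $k$-points of $\sH=H\bar n\subset G_k$. Here $H$ is the reductive group generated by $T_0$ and the root groups with $\pr{\alpha,x}\in\bZ$. Let $N_H$ be its number of positive roots.

Since $\chi_i(\tilde g)=\varpi^{-\pr{\omega_i,\nu}}\chi_i(g)$, the function $\chi_i$ vanishes on $\sH$ unless $\pr{\omega_i,\nu}\in\bZ$. So $\chi$ maps $\sH$ to $\bA^{r_\nu}$. Let $\bar a\in\bA^{r_\nu}(k)$ be the reduction of $(\varpi^{-\pr{\omega_i,\nu}}\chi_i(\ga))_i$, and let $\sF\subset\sH$ be the fiber over $\bar a$.

\begin{lem}\label{regular}
Let $g\in Pn$ with $\bar g$ regular, and let $j>0$. Put
\[L_j=\{a\in F^r\mid\val a_i\ge\pr{\omega_i,\nu}+j\text{ for all }i\}.\]
If $\chi(\ga)\in\chi(g)+L_j$, then $S(\ga,\one_{gP_j})=\vol(P_j)/\vol(L_j)$. In particular, if $\bar g\in\sF$, then
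\[S(\ga,\one_{gP^+})=\theta:=q^{-N-N_H-r+r_\nu-\pr{\rho,\eta}}.\]
\end{lem}
\begin{proof}
Grade $\mathrm{Lie}\,G_{0,k}$ by $\bQ/\bZ$, placing the root $\alpha$ in degree $\pr{\alpha,x}$. Then $P_l/P_{l+}$ is the piece of degree $l$. Let $g'\in gP^+$ and $h\in P_l$. Expanding $\chi(\widetilde{g'h})$ to first order shows that $\chi(g'h)-\chi(g')\in L_l$. Its class in $L_l/L_{l+}$ is the image under $d\chi_{\bar g}$ of the class of $h$.

Thus $d\chi_{\bar g}$ is graded. As it is surjective, so is each map $P_l/P_{l+}\to L_l/L_{l+}$. By induction on $l$, the map $\chi$ sends the uniform measure on $gP_j$ to the uniform measure on $\chi(g)+L_j$. This proves the first claim. For small $j$ we have $\vol(P_j)=q^{-N-N_H-r}$ and $\vol(L_j)=q^{-r-\pr{\rho,\eta}}=q^{-r_\nu+\pr{\rho,\eta}}$, which gives the second.
\end{proof}

We call $Pn$ the \emph{standard coset of type $J$} if $J$ is $\tau$-stable and spherical, $x$ is the barycenter of the facet of type $J$, and $n$ lifts $\tau$. For the rest of this section the coset is standard. The image of $I_0=I\cap G_0(F)$ is a Borel subgroup $B_H=T_0U_H$ of $H$, normalized by $\bar n$. The Weyl group of $H$ is $W_J$.

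Let $\cB$ be the flag variety of $H$. Each $g\in\sH$ acts on $\cB$ and changes relative positions by $\tau$. By \cite[7.2]{St68}, every $g$-stable parabolic subgroup contains a $g$-stable Borel subgroup. Put $d_g=\dim\cB^g$.

Let $T_1$ be the identity component of $T_0^\tau$, and let $T_2=(1-\tau)T_0$. These are split tori of dimensions $r_\nu$ and $r-r_\nu$, and $T_0=T_1T_2$. For $t\in T_1$ put $C_t=T_2t\bar nU_H$. This set is stable under conjugation by $B_H$.

\begin{lem}\label{springer}
Over $\bar k$, the set $\sF\cap B_H\bar n$ is the union of boundedly many $C_t$. The set $\sF_d=\{g\in\sF\mid d_g=d\}$ has dimension at most $\dim H-r_\nu-d$.
\end{lem}
\begin{proof}
The sum of the positive coroots of $H$ is fixed by $\tau$ and contracts $U_H$. Also $T_2t\bar n$ is a single $T_0$-conjugacy class. So $\chi$ is constant on $C_t$.

Let $e$ be the order of the image of $\tau$ in $W$. The value $\chi(t\bar n)$ determines the conjugacy class of $(t\bar n)^e=t^e\bar n^e\in T$. This leaves boundedly many possibilities for $t$, proving the first claim. Hence the variety of pairs $(g,B')$ with $g\in\sF$ and $B'\in\cB^g$ has dimension at most $\dim H-r_\nu$. The second claim follows.
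\end{proof}

\subsection{Lusztig varieties}
Let $\bs=(s_1,\dots,s_l)$ be a word in $J$, and let $g\in\sH(\bar k)$. Put
\[Y_\bs(g)=\{(B_0,\dots,B_l)\in\cB^{l+1}\mid\pos(B_{j-1},B_j)=s_j,\ B_l=gB_0\}.\]
Allowing also $B_{j-1}=B_j$ gives a projective variety $\bar Y_\bs(g)$. The locus $D_j=\{B_{j-1}=B_j\}$ is locally defined by one equation, and it is the variety $\bar Y$ of the word with $s_j$ deleted. If $\bs$ is a reduced word for $v$, then $Y_\bs(g)$ is the Lusztig variety $Y_v(g)=\{B_0\mid\pos(B_0,gB_0)=v\}$. Compare part (1) below with the dimension results of \cite{He23}.

\begin{lem}\label{cut}
Put $d=d_g$.
\begin{enumerate}
\item $\dim\bar Y_\bs(g)\le l+d$.
\item If $l>0$, complete subvarieties of $Y_\bs(g)$ have dimension less than $l+d$.
\item A component of $\bar Y_\bs(g)$ of dimension $l+d$ meets $Y_{\bs'}(g)$ for every subword $\bs'$ of $\bs$.
\end{enumerate}
\end{lem}
\begin{proof}
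We use induction on $l$. The case $l=0$ is clear. Let $l>0$; we begin with (2).

Braid moves and the cyclic shift $(s_1,\dots,s_l)\mapsto(s_2,\dots,s_l,\tau(s_1))$ induce isomorphisms of the varieties $Y_\bs(g)$. By \cite{HN12}, these moves and their inverses lead to one of two cases.

In the first case $s_1=s_2$. Forgetting $B_1$ maps $Y_\bs(g)$ to $\bar Y_{(s_2,\dots,s_l)}(g)$ with affine fibers. A complete subvariety therefore has dimension at most $l-1+d$.

In the second case $\bs$ is a reduced word for an element $v$ of minimal length in its $\tau$-twisted class. Let $J'$ be the support of $v\tau$. Then $v\tau$ is elliptic: it fixes no nonzero vector in the span of the coroots of $J'$ \cite{HN12}. The variety $Y_v(g)$ maps to the variety of $g$-stable parabolic subgroups of type $J'$. The target is the image of $\cB^g$, so its dimension is at most $d$.

Suppose a fiber of this map contains a complete curve. For $\xi\in X^*(T_0)$ let $\mathcal L_\xi$ be the associated line bundle on $\cB$. The degree of $\mathcal L_\xi$ on the curve is a linear function of $\xi$, given by a nonzero vector in the span of the coroots of $J'$. On $Y_v(g)$ we have $\mathcal L_\xi\cong\mathcal L_{(v\tau)^{-1}\xi}$. So the vector is fixed by $v\tau$, a contradiction. Thus complete subvarieties have dimension at most $d$, and (2) is proved.

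A component of $\bar Y_\bs(g)$ either meets some $D_j$, in codimension at most one, or is a complete subvariety of $Y_\bs(g)$. So (1) follows from (2) and induction.

For (3), let $Z$ be a component of dimension $l+d$. By (2) it meets some $D_i$. Then $Z\cap D_i$ contains a component of $D_i$ of dimension $l-1+d$. By induction this component meets all the other $D_j$. Hence $Z$ meets every $D_j$, and so contains a component of each $D_j$ of dimension $l-1+d$. Induction gives (3) for proper subwords. For $\bs'=\bs$, note that $Z$ lies in no $D_j$, by (1).
\end{proof}

A \emph{walk} for $\bs$ is a sequence $y_0,\dots,y_l$ in $W_J$ with $y_l=\tau(y_0)$, such that for each $j$ either $y_j=y_{j-1}s_j$, or $y_j=y_{j-1}>y_{j-1}s_j$. Put
\[t_\bs(q)=\sum_{\text{walks}}(q-1)^{\#\{j\,:\,y_j=y_{j-1}\}}\,q^{\#\{j\,:\,y_j>y_{j-1}\}}.\]
This is the trace of $h\mapsto\tau^{-1}(hT_{s_1}\cdots T_{s_l})$ on the Hecke algebra of $W_J$.

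\begin{lem}\label{walks}
Let $\bs$ be a reduced word of length $l$ for $v\in W_J$, and let $t\in T_1$.
\begin{enumerate}
\item The variety $Z_t=\{(g,B_0)\mid g\in C_t,\ B_0\in Y_v(g)\}$ is a finite union of rational varieties. If $t\in T_1(k)$, it has $(q-1)^{r-r_\nu}q^{N_J}t_\bs(q)$ points.
\item We have $t_\bs(q)\ge(q-1)^l$. Suppose $v\tau$ has support $J$, and exactly $e$ of the $\tau$-orbits in $J$ contribute only one letter to $\bs$. Then $t_\bs(q)\ge q^l-eq^{l-1}+O(q^{l-2})$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Fix $y=\pos(B_H,B_0)$. Conjugating by $U_H$ splits off a factor $\bA^{\ell(y)}$ and reduces us to $B_0=yB_H$. The map $g\mapsto gB_0$ is then a trivial fibration from $C_t$ onto the Schubert cell of $\tau(y)$, with fiber $T_2\times\bA^{N_J-\ell(y)}$.

Sort the galleries of type $\bs$ from $B_0$ to this cell by the walk $y_j=\pos(B_H,B_j)$. A constant step contributes $\mathbb G_m$, an ascending step $\bA^1$, and a descending step a point. Both claims follow.

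(2) The constant walk at $w_J$ contributes $(q-1)^l$. Let $o\subset J$ be a $\tau$-orbit contributing $l_o\ge1$ letters. The letters outside $o$ are descents of every element of $w_JW_o$. So the walks inside this coset contribute $(q-1)^{l-l_o}$ times the corresponding trace for $W_o$.

The group $W_o$ has type $A_1^j$ or $A_2^j$, and $\tau$ permutes its simple reflections transitively. The only $\tau$-stable simple modules of its Hecke algebra on which $\tau$ has nonzero trace are the trivial and sign modules. The trace for $W_o$ is therefore $q^{l_o}+(-1)^{l_o}$. Distinct cosets $w_JW_o$ meet only in $w_J$, so
\[t_\bs(q)\ge(q-1)^l+\sum_o(q-1)^{l-l_o}\bigl(q^{l_o}+(-1)^{l_o}-(q-1)^{l_o}\bigr).\]
The term of $o$ is zero if $l_o=1$, and is $l_oq^{l-1}+O(q^{l-2})$ otherwise.
\end{proof}

\subsection{Very special cosets}\label{very-special}
We recall Steinberg's section. Let $c=s_{\alpha_1}\cdots s_{\alpha_r}\in W$, and let $\dot c\in N_G(T)$ be any lift. The roots of $U_c=U\cap\dot cU^-\dot c^{-1}$ are $\beta_i=(1-c)\omega_i$. The set $U_c\dot c$ consists of regular elements. Over any field, both
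\begin{equation}\label{section}
\chi:U_c\dot c\to\bA^r\qquad\text{and}\qquad U\times U_c\dot c\to U\dot cU,\quad(u,z)\mapsto uzu^{-1}
\end{equation}
are isomorphisms; see \cite[7.9, 8.9]{St65} and \cite{HL}. If $c\varpi^\xi\in\tilde W$ has Newton point $\nu$, its unique fixed point $x$ satisfies $(1-c^{-1})x=\xi-\nu$. Hence
\begin{equation}\label{beta}
\pr{\beta_i,x}=\pr{\omega_i,\xi-\nu}.
\end{equation}

Now let $J$ be very special. There is a Borel subgroup of $G$ containing $T$ and $B_H$ for which the linear part of some element of $W_J\tau$ is a Coxeter element $c$ as above. This fact about affine root systems is deduced from \cite[Proposition 3.4.4]{HZZ} in \cite[\S2.2]{Sh}. In the next lemma we use this Borel subgroup as $B$. The use of Steinberg's section here follows \cite{Sh}; see also \cite{Nie23}.

A \emph{Coxeter word} is a word containing exactly one letter from each $\tau$-orbit in $J$.

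\begin{lem}\label{coxeter}
Let $\bc$ be a Coxeter word, and put $\mathcal Z_\bc^\circ=\{(g,B_\bullet)\mid g\in\sH,\ B_\bullet\in Y_\bc(g)\}$. Every $g$ occurring here is regular. The map $\chi:\mathcal Z_\bc^\circ\to\bA^{r_\nu}$ is smooth, and each geometric fiber is a single $H$-orbit. The fiber over $\bar a$ has $\#\cB(k)\,(q-1)^rq^{N_J}$ points.
\end{lem}
\begin{proof}
Let $w\in W_J\tau$ have linear part $c$. Its length is the number of $\beta_i$ that are roots of $H$, which is $r_\nu$ by \eqref{beta}. Its support is $J$, because it has a unique fixed point. So it is given by a Coxeter word. All Coxeter words are related by commutations and cyclic shifts \cite[(1.8)]{Lu76}, so we may take $\bc$ to be this one.

Then $\mathcal Z_\bc^\circ=H\times^{B_H}B_H\dot cB_H$, where $\dot c\in\sH$ lifts $c$. The double coset is the disjoint union of the sets $U_H\dot cU_H$ over all such lifts. The lifts form a $T_0$-coset, and they are conjugate under $T_0$.

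Put $\Sigma=(U_c\cap H)\dot c$, an affine space of dimension $r_\nu$. By \eqref{section}, the maps $\Sigma\to\bA^{r_\nu}$ and $U_H\times\Sigma\to U_H\dot cU_H$ are closed immersions. Each is a map between irreducible varieties of equal dimension, hence an isomorphism. All claims follow.
\end{proof}

\begin{prop}\label{finite-count}
Suppose $v\tau$ has very special support $J$. The variety
\[V=\{(g,B_0)\mid g\in\sF\text{ regular},\ B_0\in Y_v(g)\}\]
has $q^{\dim H+\ell(v)-r_\nu}(1+O(1/q))$ points over $k$.
\end{prop}
\begin{proof}
Let $\bs$ be a reduced word for $v$, of length $l$, and choose a Coxeter subword $\bc$. Put $e=\dim H+l-r_\nu$. The variety $\{(g,B_\bullet)\mid g\in\sH,\ B_\bullet\in\bar Y_\bs(g)\}$ is smooth of dimension $\dim H+l$, as one sees by projecting to $B_\bullet$. Let $\bar V$ be the fiber of $\chi$ on it over $\bar a$. Then $V$ is open in $\bar V$.

\emph{Irreducibility.} Let $Z$ be a geometric component of $\bar V$, so $\dim Z\ge e$. Let $d$ be the generic value of $d_g$ on $Z$. By Lemma~\ref{springer}, the general fiber of $Z$ over its image in $\sF$ has dimension at least $l+d$. By Lemma~\ref{cut}, it follows that $\dim Z=e$ and that $Z$ meets $\mathcal Z^\circ_\bc$.

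By Lemma~\ref{coxeter}, $\bar V\cap\mathcal Z_\bc^\circ$ is one $H$-orbit, and $\bar V$ is smooth along it. Every component contains this orbit, so $\bar V$ is geometrically irreducible. It contains points with $g$ regular. The loci $B_{j-1}=B_j$ have dimension less than $e$, again by Lemmas~\ref{springer} and~\ref{cut}. So $V$ is dense in $\bar V$.

\emph{Unirationality.} Every $g\in\sF$ is $H$-conjugate into one of finitely many $C_t$. So $V$ is covered by the images of finitely many $H\times Z_t$. By Lemma~\ref{walks}(1), $V$ is geometrically unirational.

\emph{Counting.} Over a finite extension of $k$, choose a dense open $V'\subset V$ and a finite flat cover $V''\to V'$ with $V''$ open in $\bA^e$. Then $H_c^{2e-1}(V)$ is a quotient of $H_c^{2e-1}(V')$. The latter is a summand of $H_c^{2e-1}(V'')$, which is a quotient of $H_c^{2e-2}(\bA^e\smallsetminus V'')$. By Deligne's theorem, all $H_c^i(V)$ with $i<2e$ thus have weights at most $2e-2$. The Betti numbers of $V$ are bounded, so the trace formula gives the result.
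\end{proof}

\section{A uniformity principle}\label{uniform}
In this section $Pn$ is a standard coset. We write $S_m$ for the integral $S$ formed over $F_m$.

\subsection{Two lemmas on bounded complexity}
The first lemma uses N\'eron's dilatations.

\begin{lem}\label{dilate}
Let $\cU$ be a smooth affine $\cO$-scheme of pure relative dimension $e$. Let $f_1,\dots,f_s$ be functions on it and $Z\subset\cU_k$ a constructible set. Assume that these data have bounded complexity, and let $b$ be a bounded integer. There are boundedly many morphisms $\cU_i\to\cU$ of smooth affine $\cO$-schemes, of bounded complexity and with nonempty special fibers, such that:
\begin{enumerate}
\item each is an open immersion on generic fibers, and its Jacobian is a unit times $\varpi^{e_i}$ for some $e_i$;
\item $\cU(\cO_m)=\bigsqcup_i\cU_i(\cO_m)$ for all $m$;
\item for $u\in\cU_i(\cO_m)$, the numbers $\min(b,\val f_j(u))$, and whether $u$ reduces into $Z$, depend only on $i$.
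\end{enumerate}
\end{lem}
\begin{proof}
Partition $\cU_k$ into boundedly many smooth strata of the form
\[\{h_0\ne0,\ h_1=\dots=h_a=0\},\]
with $dh_1,\dots,dh_a$ independent along the stratum. We can arrange that $Z$ is a union of strata, and that on each stratum every $f_j$ is zero or invertible.

Lift the $h$'s to $\cO$, invert $h_0$, and adjoin variables $y_1,\dots,y_a$ with $h_j=\varpi y_j$. The resulting scheme is smooth, and its Jacobian is $\varpi^a$ times a unit. Its $\cO_m$-points are the points of $\cU$ reducing into the stratum. If $f_j$ vanishes on the stratum, then $f_j/\varpi$ is a function of bounded degree on the new scheme. Repeat the construction with these functions, $b$ times in all.
\end{proof}

The image of $\cU_i(\cO_m)$ has volume
\begin{equation}\label{piece}
q^{-m(e_i+e)}\,\#\cU_i(k_m).
\end{equation}
This is $O(q^{-me_i})$ for all $m$. It is at least $\frac12q^{-me_i}$ for all large multiples $m$ of a suitable integer.

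The second lemma is an analogue of the Crofton bound for volumes of real algebraic sets.

\begin{lem}\label{crofton}
Let $X$ be a smooth affine $F$-variety of dimension $e$ and bounded complexity. Let $E/F$ be an extension of bounded degree, and let $y_1,\dots,y_e$ be rational functions on $X_E$ of bounded complexity. Suppose that they are defined and integral on a measurable set $\Omega\subset X(F)$. Then $\int_\Omega|dy_1\wedge\dots\wedge dy_e|=O(1)$.
\end{lem}
\begin{proof}
Choose an $\cO$-basis $(\epsilon_j)$ of $\cO_E$ and write $y_i=\sum_jy_{ij}\epsilon_j$. The $y_{ij}$ are rational functions over $F$ of bounded complexity, integral on $\Omega$. We have
\[|dy_1\wedge\dots\wedge dy_e|\le\max_{j_1,\dots,j_e}|dy_{1j_1}\wedge\dots\wedge dy_{ej_e}|.\]
Each map $(y_{1j_1},\dots,y_{ej_e})$ sends $\Omega$ into $\cO^e$. By B\'ezout's theorem, each of its fibers contains boundedly many points where the map is \'etale. The change of variables formula now bounds the integral of each term.
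\end{proof}

\subsection{From dimensions to uniform bounds}
Let $\Omega_b$ be the set of $g\in Pn$ at which all $r\times r$ minors of $d\chi$ have valuation at least $b$. The minors are taken in a Chevalley basis of invariant vector fields.

\begin{lem}\label{tail}
There are constants $C_1,\kappa>0$, depending only on the root datum, such that $S(\ga,\one_{\Omega_b})\le C(b)\,q^{C_1-\kappa b}$. The constant $C(b)$ depends only on the root datum and on $b$.
\end{lem}
\begin{proof}
Choose $E/F$ of bounded degree over which $\ga$ is conjugate to some $t\in T(E)$. We use the charts of the Grothendieck--Springer resolution over $E$. The sets $\dot wU^-(\cO_E)B$ cover $(G/B)(E)$. So every stable conjugate of $\ga$ can be written as
\[g=(\dot wu)\,tu'\,(\dot wu)^{-1},\qquad w\in W,\quad u\in U^-(\cO_E),\quad u'\in U(E).\]
Fix $w$. Then $(u,u')$ are coordinates of bounded complexity on an open subset of $(G/G_\ga)_E$. All $\alpha(t)$ are units. Hence the Jacobian of $z\mapsto t^{-1}ztz^{-1}$ on $U$ has absolute value $|D(\ga)|^{1/2}$, and
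\[|D(\ga)|^{1/2}|\omega|=|du\wedge du'|.\]
For $g\in Pn$ the coordinates of $u'$ have absolute value at most $q^{O(1)}$. After rescaling them we obtain coordinates $z\in\cO_E^{2N}$, in which the measure is $q^{O(1)}|dz|$.

The reduction of $\varpi^{-\nu}tU$ contains a regular element \cite[Theorem 1.2]{St65}. So some minor of $d\chi$ at $tu'$, viewed as a polynomial in $z$, has a coefficient of absolute value at least $q^{-O(1)}$. Divide this polynomial by its largest coefficient, and call the result $f$. Then $f$ has bounded degree, and $\val f\ge b-C_2$ on $\Omega_b$, for a bounded integer $C_2$.

Let $b'=e(E/F)(b-C_2)$, which we may assume positive. Apply Lemma~\ref{dilate} over $E$ to $\bA^{2N}$, $f$ and $b'$, with bounds now depending on $b$. Over any unramified extension of $E$, with residue cardinality $Q$, the set where $f\equiv0\bmod\varpi_E^{b'}$ has volume $O(Q^{-\kappa b'})$. Here $\kappa>0$ depends only on $N$ and $\deg f$. This is the usual sublevel estimate: factor $f$ in one variable, and induct on the number of variables. By \eqref{piece}, each piece $\cU_i$ inside this set has $e_i\ge\kappa b'$.

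On $\cU_i(\cO_E)$ we have $|dz|=|\varpi_E|^{e_i}\max|dy_1\wedge\dots\wedge dy_{2N}|$, where the $y_j$ run over the affine coordinates of $\cU_i$. By Lemma~\ref{crofton}, the stable conjugates of $\ga$ in this piece have $|dz|$-measure at most $C(b)q^{-\kappa(b-C_2)}$. Summing over $i$ and $w$ proves the lemma.
\end{proof}

\begin{prop}\label{principle}
Let $A\subset Pn$ be the preimage of a constructible subset of $\sH$ of bounded complexity, and let $j$ be a bounded real number. Suppose that for every sufficiently divisible $m_0$, the numbers $q^{mj}S_m(\ga,\one_A)$ have an upper bound along an infinite set of multiples $m$ of $m_0$. This bound may depend on all the data. Then $S(\ga,\one_A)=O(q^{-j})$.
\end{prop}
\begin{proof}
The coset $Pn$ is covered by $|W_J|$ translates of the big cell of $P$. Each has coordinates in $T_0(\cO)\times\cO^{2N}$, in which $|\omega_{G_0}|$ is a constant multiple of the standard measure. It suffices to treat one such chart. There the functions
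\[f_i=\varpi^{-\lceil\pr{\omega_i,\nu}\rceil}(\chi_i-\chi_i(\ga))\]
are Laurent polynomials of bounded degree. Their coefficients are integral, because their values are integral over all $\cO_m$.

By Lemma~\ref{tail} we can choose a bounded $b$ such that the locus where all maximal minors of $df$ vanish modulo $\varpi^b$ contributes $O(q^{-j})$. Let $A'$ be the rest of $A$ in the chart. It is a union of residue classes modulo $\varpi^b$. By Hensel's lemma, $f$ sends the uniform measure on such a class to the uniform measure on a coset of a lattice containing $\varpi^{2b}\cO^r$. So there is a number $c'$, independent of $m$, with
\[S_m(\ga,\one_{A'})=q^{mc'}\vol\{u\in A'(\cO_m)\mid f(u)\equiv0\bmod\varpi^{2b}\}.\]
By Lemma~\ref{dilate}, the volume is a sum of boundedly many terms \eqref{piece}. The hypothesis forces $c'-e_i\le-j$ for each of them. Taking $m=1$ gives the result.
\end{proof}

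\section{Counting in the basic case}\label{basic}
\subsection{Affine Springer fibers}
In this subsection $\ga$ is fixed. In mixed characteristic we use the perfect affine flag varieties of \cite{Zhu,BS}. Let $Pn$ be a standard coset, taken over $\breve F$. Let $A\subset Pn$ be stable under $P$-conjugation, and defined over $k$ by a constructible condition modulo a power of $\varpi$. Put
\[X_A(\ga)=\{hP\in G_0(\breve F)/P\mid h^{-1}\ga h\in A\}.\]
For $A=I_0n$ this is the affine Springer fiber $\Fl_\ga$.

\begin{lem}\label{dictionary}
Each $X_A(\ga)$ has finite dimension. There is a number $e(\ga)$, independent of $P$ and $A$, with the following property. Let $m_0$ be sufficiently divisible, and let $m/m_0$ run through the large primes. Then $S_m(\ga,\one_A)$ lies between two fixed positive multiples of $q^{m(\dim X_A(\ga)+e(\ga)-N+N_J)}$.
\end{lem}
\begin{proof}
Let $T'$ be the centralizer of $\ga$ in $G_0$. Let $L\subset T'(\breve F)$ be the lattice of values at $\varpi$ of its $\breve F$-rational cocharacters. It acts freely on $G_0(\breve F)/P$.

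Pass to a Galois extension of $\breve F$ splitting $T'$. By the Iwasawa decomposition, the fixed points of $\ga$ in the building lie within a fixed distance of the apartment of $T'$. The projection to this apartment of a Galois-fixed point is Galois-fixed, and $L$ acts cocompactly on the Galois-fixed part of the apartment. Hence $X_A(\ga)$ is the union of the $L$-translates of a constructible set of finite type; compare \cite{KL}.

Since $H^1(F_m,G_0)=1$, the $G_0(F_m)$-orbits in the stable class are indexed by $H^1(F_m,T')$. By Tate--Nakayama duality, its order is the same for all multiples $m$ of a sufficiently divisible $m_0$. Restriction from $F_{m_0}$ is injective when $m/m_0$ is prime to this order, and is then bijective. So for our $m$ the orbits have representatives $\ga'$ in a fixed finite set. They are all conjugate to $\ga$ over $\breve F$, as $H^1(\breve F,T')=1$.

Give $T'(F_m)$ the measure of the N\'eron model. Let $q^{me(\ga)}$ be the resulting change of normalization. The orbit of $\ga'$ contributes
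\[q^{me(\ga)}\,\frac{\vol P(\cO_m)}{\vol(L\backslash T'(F_m))}\,\#\bigl(L\backslash X_A(\ga')(k_m)\bigr).\]
The fraction lies between two fixed positive multiples of $q^{-m(N-N_J)}$. The Lang--Weil estimate finishes the proof.
\end{proof}

The next argument goes back to Spaltenstein and to Kazhdan--Lusztig \cite{KL}. When the residue characteristic does not divide $|W|$, the statement is in \cite{He23}.

\begin{lem}\label{equi}
Every nonempty open subset of $\Fl_\ga$ has dimension $\dim\Fl_\ga$.
\end{lem}
\begin{proof}
The set $\Fl_\ga$ is the fixed locus of $hI_0\mapsto\ga hn^{-1}I_0$. This map changes relative positions by $\tau$, so the relative position of two points of $\Fl_\ga$ is $\tau$-fixed.

Fix $y\in\Fl_\ga$. Among the irreducible projective subvarieties $Z\subset\Fl_\ga$ of maximal dimension and the points $z\in Z$, choose a pair for which $\pos(z,y)$ has minimal length. It suffices to show that $z=y$.

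Suppose not, and let $o$ be a $\tau$-orbit of left descents of $\pos(z,y)$. Let $z'$ be the chamber nearest to $y$ in the residue of type $o$ through $z$. Then $z'\in\Fl_\ga$, $\pos(z,z')=w_o$, and $z'$ is closer to $y$ than $z$ is.

The pairs $(z_1,z_2)$ with $z_1\in Z$ and $\pos(z_1,z_2)=w_o$ form a bundle of affine spaces of dimension $\ell(w_o)$ over $Z$. The condition $z_2\in\Fl_\ga$ is locally given by $\ell(w_o)$ equations. Let $Z'$ be a component of this locus through $(z,z')$, so $\dim Z'\ge\dim Z$. By the choice of $(Z,z)$, the closure of the second projection of $Z'$ has dimension less than $\dim Z$. So the fiber of this projection through $(z,z')$ has positive dimension.

It follows that $Z$ contains a complete curve inside the residue of $z'$. The only $\tau$-fixed elements of $W_o$ are $1$ and $w_o$, and the chambers opposite to $z'$ in the residue form an affine space. So the curve contains $z'$. Thus $z'\in Z$, contradicting the choice of $z$.
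\end{proof}

\subsection{Iwahori double cosets}
Let $w=v\tau$ have spherical support $J$. Put
\[s(\ga,w)=q^{N-\ell(w)+\pr{\rho,\eta}}\,S(\ga,\one_w).\]
With this normalization, \eqref{paths} gives
\begin{equation}\label{expansion}
S(\ga,\one_\la)=q^{\pr{\rho,\la}}\sum_{p\in\mathcal P(\la,\nu)}\pi_p\,s(\ga,w_p).
\end{equation}

\begin{thm}\label{iwahori}
We have $s(\ga,w)=O(1)$. If $J$ is very special, then $s(\ga,w)=1+O(1/q)$. If $J$ is very special and $\ell(w)=r_\nu$, then $s(\ga,w)=(1-q^{-1})^r$.
\end{thm}
\begin{proof}
We first bound $\dim\Fl_\ga$. Choose a very special standard coset, and let $R$ be the set of elements of $I_0n$ whose reduction in this coset is regular. By Lemmas~\ref{coxeter} and~\ref{regular}, the coset contains a stable conjugate of $\ga$ with regular reduction. That reduction fixes a point of $\cB$, so $X_R(\ga)$ is a nonempty open subset of $\Fl_\ga$. By Lemmas~\ref{regular} and~\ref{springer},
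\[S(\ga,\one_R)=O(\theta\,q^{N_H+r-r_\nu})=O(q^{-N-\pr{\rho,\eta}}),\]
and likewise over each $F_m$. Lemmas~\ref{dictionary} and~\ref{equi} now give
\[\dim\Fl_\ga+e(\ga)\le-\pr{\rho,\eta}.\]

Now take the standard coset of type $J$, and let $A_d=\{g\in Pn\mid d_{\bar g}=d\}$. The projection from $\Fl_\ga$ has fibers of dimension $d$ over $X_{A_d}(\ga)$. So $\dim X_{A_d}(\ga)\le\dim\Fl_\ga-d$. Lemma~\ref{dictionary} and Proposition~\ref{principle} give the uniform bound
\begin{equation}\label{mass}
S(\ga,\one_{A_d})=O(q^{N_J-N-d-\pr{\rho,\eta}}).
\end{equation}
Averaging over conjugation by $P$, we may replace $\one_w$ by the function
\[g\mapsto\#Y_v(\bar g)(k)/\#\cB(k)\qquad(g\in Pn).\]
On $A_d$ this function is $O(q^{\ell(w)+d-N_J})$, by Lemma~\ref{cut}(1). With \eqref{mass} this proves the first claim.

Let $J$ be very special. If $\bar g$ is not regular, then $Y_\bc(\bar g)$ is empty for every Coxeter word $\bc$, by Lemma~\ref{coxeter}. Lemma~\ref{cut}(3) then gives $\dim Y_v(\bar g)\le\ell(w)+d_{\bar g}-1$. By \eqref{mass}, these elements contribute $O(1/q)$ to $s(\ga,w)$. If $\ell(w)=r_\nu$, they contribute nothing.

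By Lemma~\ref{regular}, the elements with regular reduction contribute $\theta\,\#V(k)/\#\cB(k)$ to $S(\ga,\one_w)$. Proposition~\ref{finite-count} gives the second claim, and the count in Lemma~\ref{coxeter} gives the third.
\end{proof}

\begin{cor}\label{asymptotic}
For central $\nu$ we have $S(\ga,\one_\la)=m_{\la\mu}q^{\pr{\rho,\la}}(1+O(1/q))$.
\end{cor}
\begin{proof}
Insert Theorem~\ref{known}(3), Proposition~\ref{weights} and Theorem~\ref{iwahori} into \eqref{expansion}.
\end{proof}

\subsection{Small residue fields}
Corollary~\ref{asymptotic} gives no lower bound when $q$ is small. We obtain one from the exact formula in Theorem~\ref{iwahori}. Call a top path \emph{Coxeter} if $\ell(w_p)=r_\nu$.

\begin{prop}\label{few}
At most $\sum_{i=1}^r(m_{\la\eta}-m_{\la,\eta-\alpha_i^\vee})$ top paths in $\mathcal P(\la,\nu)$ are not Coxeter.
\end{prop}
\begin{proof}
The statement involves neither $F$ nor $\ga$. We fix $\la$ and $n$, let $q\to\infty$ through unramified extensions, and evaluate \eqref{expansion} to second order at a well chosen $\ga$. In this proof the error terms may depend on $\la$.

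\emph{Choice of $\ga$.} The element $\bar n$ is the same for all standard cosets. A general $t\in T_1$ has the following properties for every $J$.
\begin{enumerate}
\item[(a)] The set $C_t$ is a single $B_H$-conjugacy class. Indeed, $T_1$ contains a cocharacter contracting $U_H$, so $1-\mathrm{Ad}(t\bar n)$ is invertible on $\mathrm{Lie}\,U_H$.
\item[(b)] The conjugation map $H\times^{B_H}C_t\to\sH$ is injective. By the same invertibility, the fixed points of $t\bar n$ on $\cB$ are the $yB_H$ with $y\in W_J^\tau$. This group acts faithfully on $T_1$, so $\dot y^{-1}t\bar n\dot y\notin C_t$ for $y\neq1$.
\item[(c)] The element $t\bar n$ is regular. For very special $J$, the coset $B_H\bar n$ contains regular elements by Lemma~\ref{coxeter}. They form an open set, so (c) follows from (a).
\end{enumerate}
For large $q$, choose such a $t\in T_1(k)$. Let $M$ be the centralizer of $T_1$ in $G$. It is a Levi subgroup of semisimple rank $r-r_\nu$, and it contains $n$. Choose $\ga\in M(F)\cap I_0n$, regular semisimple in $G$, with reduction $t\bar n$.

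\emph{A lower bound for each path.} Let $w=v\tau$ have spherical support, and let $\bs$ be a reduced word for $v$. By (a)--(c), there are at least $\#\cB(k)\,\#Z_t(k)$ rational pairs $(g,B_0)$ with $g\in\sF$ regular and $B_0\in Y_v(g)$. So Lemmas~\ref{regular} and~\ref{walks}(1) give
\begin{equation}\label{generic}
s(\ga,w)\ge(1-q^{-1})^{r-r_\nu}q^{-\ell(w)}t_\bs(q).
\end{equation}

\emph{The exact value.} The element $\tau$ stabilizes an alcove of $M$ and has a unique fixed point in the reduced apartment of $M$. So for $M$ the only $\tau$-stable spherical set is empty, and all paths with Newton point $\nu$ end at $\tau$. Apply \eqref{expansion}, \eqref{total} and Theorem~\ref{iwahori} to $M$. For every spherical function $h$ on $M(F)$ we get
\[S^M(\ga,h)=(1-q^{-1})^{r-r_\nu}W_M(q^{-1})\Av^M_\nu(h).\]
Conjugate $M$ to a standard Levi subgroup. The coweight $\eta$ is the same for $M$ and $G$, by its uniqueness. Put $\Sigma_M=\sum_{\beta\in Q_M^+}\hat\one_\la(\eta-\beta)q^{-\pr{\rho,\la+\beta}}$, and define $\Sigma_G$ in the same way. By \eqref{descent} and Lemma~\ref{volume},
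\[S(\ga,\one_\la)=(1-q^{-1})^{r-r_\nu}W(q^{-1})q^{\pr{\rho,\la}}\Sigma_M .\]

\emph{Comparison.} Let $\bs_p$ be a reduced word for $v_p$. By \eqref{expansion}, \eqref{generic} and \eqref{total},
\[W(q^{-1})\bigl(\Sigma_M-(1-q^{-1})^{r_\nu}\Sigma_G\bigr)\ \ge\ \sum_p\pi_p\bigl(q^{-\ell(w_p)}t_{\bs_p}(q)-(1-q^{-1})^{r_\nu}\bigr).\]
The left side is $q^{-1}\sum_i(m_{\la\eta}-m_{\la,\eta-\alpha_i^\vee})+O(q^{-2})$, where the sum is over the $r_\nu$ simple roots outside $M$.

On the right we use Lemma~\ref{walks}(2). A Coxeter top path contributes at least $0$. Any other top path contributes at least $q^{-1}+O(q^{-2})$. A path that is not a top path contributes at least $-O(q^{-2})$. Letting $q\to\infty$ gives the bound with the sum over the simple roots outside $M$. The remaining summands are nonnegative by Corollary~\ref{minuscule}.
\end{proof}

\begin{lem}\label{ratio}
Suppose the root system is irreducible, and let $\beta$ be in the coroot lattice $Q$. Then $m_{\la,\eta-\beta}/m_{\la\eta}\to1$ as $\la\to\infty$ through the dominant elements of $\eta+Q$.
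\end{lem}
\begin{proof}
By Corollary~\ref{minuscule}, the functions $\xi\mapsto m_{\la\xi}/m_{\la\eta}$ on $\eta+Q$ take values in $[0,1]$. Let $\phi$ be a pointwise limit along a sequence $\la\to\infty$. We must show that $\phi=1$.

The function $\phi$ is $W$-invariant and decreases along the dominance order. As the root system is irreducible, each dominant element of $\eta+Q$ is dominated by all but finitely many others. So $\phi$ has a limit $\phi_\infty$ at infinity.

Multiplying the character of $V_\la$ by $\prod_{\alpha>0}(1-e^{-\alpha^\vee})$ gives a function whose support leaves every finite set as $\la\to\infty$, by Weyl's character formula. So this product of difference operators kills $\phi$, and hence $\phi-\phi_\infty$. Each factor is injective on functions tending to zero at infinity. Therefore $\phi$ is constant, equal to $\phi(\eta)=1$.
\end{proof}

\begin{thm}\label{basic-thm}
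For central $\nu$ we have $S(\ga,\one_\la)\approx m_{\la\mu}q^{\pr{\rho,\la}}$.
\end{thm}
\begin{proof}
Both sides vanish unless $\nu\le\la$, so assume $\nu\le\la$. Let $G_1,\dots,G_s$ be the simple factors of $G_0$. The map $G\to\prod_i(G/\prod_{j\ne i}G_j)$ identifies the stable class of $\ga$, its measure, and its intersection with $K\varpi^\la K$ with the corresponding products. So both sides factor, and we may assume the root system irreducible. By Corollary~\ref{asymptotic}, it remains to prove $m_{\la\mu}q^{\pr{\rho,\la}}=O(S(\ga,\one_\la))$ for bounded $q$.

By Proposition~\ref{few} and Lemma~\ref{ratio}, at least half of the top paths are Coxeter, unless $\la$ lies in a finite set depending only on the root datum. Outside this set, \eqref{expansion} and Theorem~\ref{iwahori} give
\[S(\ga,\one_\la)\ge\tfrac12(1-q^{-1})^{3N+r}\,m_{\la\mu}q^{\pr{\rho,\la}}.\]

Now let $\la$ be in the finite set. Choose a lift $n$ of $c\varpi^{w_0\la}$ with determinant $\delta$, where $w_0$ is the longest element of $W$. Let $x$ be its fixed point and $P$ the corresponding parahoric subgroup. By \eqref{beta}, $\pr{\beta_i,x}\le0$ for all $i$.

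By \eqref{section} there is $g=\prod_iu_{\beta_i}(b_i)\,n$ with $b_i\in F$ and $\chi(g)=\chi(\ga)$. The first map in \eqref{section} is an isomorphism over every field, hence also over the integers of $\bar F$. So $\tilde g$ is integral, and its reduction is regular. This means $\val b_i\ge-\pr{\beta_i,x}\ge0$, so $g\in Pn\cap K\varpi^\la K$.

For some bounded $j$ we have $P_j\subset K$, and then $gP_j\subset K\varpi^\la K$. Lemma~\ref{regular} gives $S(\ga,\one_\la)\ge q^{-O(1)}$. This suffices, since $q$ and $\la$ are bounded.
\end{proof}

\section{Counting in general}\label{general}
\subsection{Descent to the centralizer of the Newton point}
Let $\ga\in G(F)$ be any regular semisimple element, and let $\nu=\nu_\ga$.

\begin{thm}\label{main}
For every spherical function $f\ge0$ we have $S(\ga,f)\approx\Av_\nu(f)$. In particular, for every dominant $\la$,
\[S(\ga,\one_\la)\approx m_{\la\mu}q^{\pr{\rho,\la}}.\]
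\end{thm}
\begin{proof}
Suppose first that $\nu$ is central. For $f=\one_\la$ the first claim follows from Theorem~\ref{basic-thm} and Proposition~\ref{weights}. The constants do not depend on $\la$, so the claim extends to all nonnegative combinations of the $\one_\la$.

In general, let $M$ be the centralizer of $\nu$, and conjugate $\ga$ into $M_\nu$. The derived group of $M$ is simply connected, there are finitely many possible $M$, and $f^M\ge0$. By \eqref{descent}, the central case for $M$, and Lemma~\ref{volume},
\[S(\ga,f)\approx S^M(\ga,f^M)\approx\Av_\nu^M(f^M)=\Av_\nu(f).\]
The second claim now follows from Proposition~\ref{weights}.
\end{proof}

\subsection{Proof of the main results}
The theorem of the introduction follows from Theorem~\ref{main} and \eqref{count-S}.

For the corollary, choose a regular $\ga'\in\varpi^\mu T(\cO)$. By Theorem~\ref{main}, $S(\ga,\one_\la)\approx S(\ga',\one_\la)$ for all $\la$. Hence $S(\ga,f)\approx S(\ga',f)$ for all spherical $f\ge0$. By \eqref{descent}, $S(\ga',f)=W(q^{-1})\hat f(\mu)$, and we conclude by \eqref{count-S}.\qed

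\end{document}
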